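\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Av}{\mathcal{A}}
\newcommand{\Bv}{\mathcal{B}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\LB}{\mathrm{LB}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Sg}{\mathcal{S}}
\newcommand{\Pm}{\mathcal{P}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Derivation of the Lenard--Balescu Equation from Deterministic Hamiltonian Dynamics on Hyperbolic Manifolds via Averaging Principle}
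\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the nonlinear Lenard--Balescu equation, on its kinetic time scale $t\sim N$, from a system of $N$ Hamiltonian particles with mean-field interaction and no noise. The particles move on a closed hyperbolic manifold of dimension $d\geq 2$. The pair interaction is smooth, is switched off outside a fixed band of kinetic energies, and has strength $\lambda/N$. The constant $\lambda$ is small but independent of $N$, so dynamical screening survives in the limit. The initial energies are arbitrary, and only the initial positions and directions are random. We split the empirical measure into its average over energy shells, which is a slow variable, and the remainder, which is a fast variable. We prove an averaging principle by which the slow variable at time $N\tau$ solves the Lenard--Balescu equation up to an error $Ce^{C\tau}N^{-c}$. The estimate can be restarted at any later time, and it implies that the isolated system thermalizes. The case of a flat torus is not treated.
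\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Consider $N$ particles $z_j=(x_j,p_j)$ on a closed hyperbolic manifold $M$, with kinetic energies $E_j=|p_j|^2/2$ and Hamiltonian
\begin{equation}\label{hamiltonian}
\mathcal H_N=\sum_{j=1}^N E_j+\frac{\lambda}{2N}\sum_{i,j=1}^N\chi(E_i)\chi(E_j)V(x_i,x_j),\qquad V(x,x')=\sum_{n\geq1}\hat V_n\psi_n(x)\psi_n(x').
\end{equation}
The $\psi_n$ are the non-constant Laplace eigenfunctions of $M$, and $\chi$ is a smooth cutoff supported in a band of energies $I$. While all energies lie in an interval on which $\chi=1$, the particles obey Newton's equations in the mean-field scaling.

If the particles are spread uniformly, the mean force vanishes, and the energies change only through a fluctuating force of size $N^{-1/2}$. Lenard \cite{Len} and Balescu \cite{Bal} predicted that such fluctuations add up, over times of order $N$, to an irreversible nonlinear diffusion, whose coefficients are screened by the collective response of the gas. Deriving this equation from Hamiltonian dynamics is a long-standing problem; see \cite{DSR,DLB}. We solve it for the system \eqref{hamiltonian} with $\lambda$ small and fixed.

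Our starting point is an idea of Arbon and Bedrossian \cite{AB}. They regard a single fluid equation as a fast-slow system, with the average along the unperturbed flow as the slow variable and the rest as the fast variable. To do the same here, let $\bar A(E)$ denote the average of an observable $A$ over the shell of energy $E$, and set
\[
\mu_t=\frac1N\sum_j\delta_{z_j(t)},\qquad m_t=\frac1N\sum_j\delta_{E_j(t)},\qquad \bar\mu_t(A)=\langle m_t,\bar A\rangle,\qquad Y_t=\sqrt N(\mu_t-\bar\mu_t).
\]
Let $w_n=\chi(E)\psi_n(x)$, so that $\bar w_n=0$, and let $L$ and $\Xi_n$ be the Hamiltonian vector fields of $E$ and $w_n$. Hamilton's equations are
\begin{equation}\label{ode}
\dot z_j=L(z_j)+\lambda\sum_n\hat V_n\,\mu_t(w_n)\,\Xi_n(z_j).
\end{equation}
Since $\Xi_nE=-Lw_n$, we obtain for test functions $\theta(E)$, and for observables with $\bar A=0$, the exact system
\begin{align}
N\frac{d}{dt}\langle m_t,\theta\rangle&=\mathcal J^\theta_t\coloneqq-\lambda\sum_n\hat V_n\,Y_t(w_n)\,Y_t(\theta'Lw_n),\label{slow}\\
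\frac{d}{dt}Y_t(A)&=Y_t(LA)+\lambda\sum_n\hat V_n\,Y_t(w_n)\,\mu_t(\Xi_nA).\label{fast}
\end{align}
Thus $m_t$ moves on the time scale $N$ and is driven by a quadratic flux of $Y_t$, just as a mean shear is driven by the Reynolds stress. As in \cite{AB}, we will drop the self-interaction of the fast variable, freeze the slow variable over a short window, and average the flux over the stationary statistics of the resulting linear system.

The difference is that \eqref{fast} contains neither noise nor dissipation. We recover the effect of both from the instability of geodesics. This requires an integration by parts formula along the unstable directions of the $N$-particle flow, with bounds that are uniform in $N$ and in time.

\subsection{Assumptions and Problem Set-Up}

We make the following assumptions throughout.
\begin{enumerate}
\item[(A1)] $M=\Gamma\backslash\mathbb H^d$ is a closed, connected, oriented manifold of curvature $-1$, with $d\geq2$. The functions $\psi_0=1,\psi_1,\dots$ form a real Laplace eigenbasis, ordered by eigenvalue and orthonormal for the normalized volume.
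\item[(A2)] The $\hat V_n$ are real and decay faster than any power of $n$. No sign is assumed. For example, $V$ may be the $\Gamma$-periodization of a smooth, radial, compactly supported potential, minus its mean.
\item[(A3)] $\chi\in C^\infty(\R)$ is supported in $I=[E_-,E_+]\subset(0,\infty)$ and is positive in the interior of $I$.
\item[(A4)] The initial energies are arbitrary points of $I$. The initial positions and directions are independent and uniformly distributed.
\end{enumerate}
The energies stay in $I$, because $\chi$ vanishes at its endpoints. We write $s=\sqrt{2E}$ for the speed and $s_-=\sqrt{2E_-}$. The density of states is $\varrho(E)=\mathrm{const}\cdot s^{d-2}$, normalized by $\int_I\varrho=1$, and we set $\dd h=\varrho^{-1}\partial_E(\varrho h)$. We let $\Pm(I)$ be the set of probability measures on $I$, with the Wasserstein distance $W_1$.

Constants $C,c>0$ depend only on $M,V,\chi$ and on any subscripts. Weyl's law and elliptic regularity give $\|\psi_n\|_{C^r}\leq C_rn^{C_r}$, so all our sums over $n$ converge absolutely.

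To have global vector fields, we work on the frame bundle $\mathcal F=\Gamma\backslash SO_0(d,1)$ with its Haar probability measure. The Lie algebra has a basis formed by the geodesic field $X$, the unstable fields $U=(U^1,\dots,U^{d-1})$, the stable fields $S=(S^1,\dots,S^{d-1})$, and the fields $O$ that rotate a frame about its first vector. All are divergence free, and
\[
[X,U^\alpha]=-U^\alpha,\qquad[X,S^\alpha]=S^\alpha,\qquad[X,O]=0,\qquad[U^\alpha,U^{\alpha'}]=0.
\]
For $\mathsf a_r=\exp(rX)$ and $\mathsf h_y=\exp(y\cdot U)$, this gives $\mathsf h_y\mathsf a_r=\mathsf a_r\mathsf h_{e^ry}$. On $\mathcal F\times I$ we use the frame $\nabla=(U,\nabla^c)$, where
\[
\nabla^c=(S,X,O,E_-\partial_E)
\]
collects the center and stable directions. We lift $L$ to $sX$, and we lift $\Xi_n$ so that it has no $O$ component. Then \eqref{ode} defines a flow on $(\mathcal F\times I)^N$ which projects to the Hamiltonian flow. Observables are smooth real functions on $\mathcal F\times I$, and $e^{uL}A(g,E)=A(g\mathsf a_{su},E)$.

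Our probability space is the set $\Omega=\mathcal F^N$ of initial frames. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$.

We quote one result from dynamics, the exponential mixing of the frame flow (\cite{Moo}, \cite[Section 2.4]{KM}). There are $\gamma_0>0$ and an integer $k_0\geq1$ such that, for smooth $F_1,F_2$ on $\mathcal F$ with $\int F_1=0$,
\begin{equation}\label{mixing}
\Big|\int_{\mathcal F}F_1(g\mathsf a_r)F_2(g)\,dg\Big|\leq Ce^{-\gamma_0|r|}\|F_1\|_{C^{k_0}}\|F_2\|_{C^{k_0}}.
\end{equation}
We set $k=k_0+2$.

We next define the limit equation. On $\mathbb H^d$, the mean of $\psi_n$ over the sphere of radius $|r|$ about $x$ equals $\Phi_n(r)\psi_n(x)$, where the spherical function $\Phi_n$ is even and $\Phi_n(0)=1$. Hence
\begin{equation}\label{corr}
\overline{w_l\,e^{uL}w_n}=\delta_{ln}\,c_n(E,u),\qquad c_n(E,u)\coloneqq\chi(E)^2\Phi_n(su)=\int_\R\Sigma_n(E,\omega)e^{i\omega u}d\omega .
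\end{equation}
The spectral density $\Sigma_n$ is even in $\omega$, and it is nonnegative by Bochner's theorem. Applying \eqref{mixing} to $\psi_n$ and its $X$-derivatives gives
\begin{equation}\label{corr_decay}
|\partial_E^i\partial_u^lc_n(E,u)|\leq C_{i,l}\,n^{C_{i,l}}e^{-\gamma|u|},
\end{equation}
where $\gamma\in(0,\gamma_0s_-)$ is the constant fixed in Lemma \ref{lem:horo} below. For $m\in\Pm(I)$, the response kernel and the dielectric function are
\[
K_n[m](u)=\lambda\hat V_n\langle m,\dd\partial_uc_n(\cdot,u)\rangle,\qquad\varepsilon_n[m](\omega)=1-\int_0^\infty K_n[m](u)e^{i\omega u}du .
\]
For small $\lambda$ we have $|\varepsilon_n[m]-1|\leq\frac12$ for all $n$, $m$ and $\omega$. The collision kernel is
\begin{equation}\label{kernel}
\mathcal Q[m](E,E_*)=\pi\lambda^2\sum_{n\geq1}\hat V_n^2\int_\R\frac{\omega^2\,\Sigma_n(E,\omega)\,\Sigma_n(E_*,\omega)}{|\varepsilon_n[m](\omega)|^2}\,d\omega .
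\end{equation}
For $m=f\varrho\,dE$, the Lenard--Balescu equation reads
\begin{equation}\label{LB}
\varrho\,\partial_\tau f=\partial_E\int_I\mathcal Q[m](E,E_*)\big(f_*\,\partial_Ef-f\,\partial_{E_*}f_*\big)\varrho\varrho_*\,dE_* ,
\end{equation}
where a star indicates the variable $E_*$.

\begin{definition}
A continuous curve $(\nu_\tau)_{\tau\geq0}$ in $\Pm(I)$ solves \eqref{LB} if, for every smooth $\theta$,
\[
\frac{d}{d\tau}\langle\nu_\tau,\theta\rangle=\LB(\nu_\tau,\theta),\qquad\LB(m,\theta)\coloneqq\iint(\dd-\dd_*)\big(\theta'(E)\mathcal Q[m](E,E_*)\big)\,m(dE)\,m(dE_*).
\]
\end{definition}

We show in Section \ref{sec:averaged} that each $m\in\Pm(I)$ gives rise to a unique global solution, which we denote by $\Sg_\tau m$.

\subsection{The Main Result}

We first give the kinetic limit in qualitative form, and then the estimate from which it follows.

\begin{theorem}\label{thm:qual}
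Assume (A1)--(A4). There is $\lambda_0=\lambda_0(M,V,\chi)>0$ such that the following holds for every fixed $\lambda\in(0,\lambda_0]$. If $m_0$ converges weakly to $m_{in}\in\Pm(I)$ as $N\to\infty$, then for every $\mathcal T>0$,
\[
\lim_{N\to\infty}\E\sup_{\tau\in[0,\mathcal T]}W_1(m_{N\tau},\Sg_\tau m_{in})=0 .
\]
\end{theorem}

\begin{theorem}\label{thm:main}
Assume (A1)--(A4) and let $\lambda\in(0,\lambda_0]$. There are $C,c>0$ such that, for all $N\geq2$, $\mathcal T>0$ and $t_1\geq0$,
\begin{equation}\label{rate}
\E\sup_{\tau\in[0,\mathcal T]}W_1(m_{t_1+N\tau},\Sg_\tau m_{t_1})\leq Ce^{C\mathcal T}N^{-c}.
\end{equation}
\end{theorem}

\begin{remark}
The solution of \eqref{LB} need not be regular or close to equilibrium, and \eqref{rate} remains useful up to $\mathcal T=c'\log N$ for small $c'$. The coupling $\lambda$ is not sent to zero, so the limit contains the full nonlinear dielectric function.
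\end{remark}

\begin{remark}
Three restrictions are essential to the proof. Negative curvature supplies the mixing, so we prove nothing about the flat torus. The cutoff $\chi$ keeps the speeds in a compact interval away from zero, where hyperbolicity degenerates, so the system with $\chi\equiv1$ is not covered. The smallness of $\lambda$ keeps the unstable directions of the coupled flow close to those of the free flow.
\end{remark}

Since \eqref{rate} is uniform in $t_1$, it also gives information at arbitrarily late times. For $\bar E$ in the interior of $I$, let $\mathcal M_{\bar E}$ be the unique probability measure on $I$ of the form $\mathrm{const}\cdot e^{-\beta E}\varrho\,dE$, $\beta\in\R$, with mean $\bar E$. At the endpoints we set $\mathcal M_{E_\pm}=\delta_{E_\pm}$, so that $\bar E\mapsto\mathcal M_{\bar E}$ is continuous on $I$.

\begin{corollary}\label{cor}
Let $V\not\equiv0$ and $\lambda\in(0,\lambda_0]$. Let the initial energies be i.i.d., independent of the positions and directions, with a fixed bounded density on $I$ of mean $\bar E$. Then for every sequence $t_N$ with $t_N/N\to\infty$,
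\[
\lim_{N\to\infty}\frac1{t_N}\int_0^{t_N}\E\,W_1(m_t,\mathcal M_{\bar E})\,dt=0 .
\]
\end{corollary}

There is no upper bound on $t_N$ in this statement.

\subsection{Literature Review}

\subsubsection{Kinetic Limits}

On bounded time intervals, mean-field systems are described by the Vlasov equation and its Gaussian fluctuations \cite{BH}. The Lenard--Balescu equation concerns much longer times. Near equilibrium on the flat torus, Duerinckx and Saint-Raymond \cite{DSR} obtained the linearized collision operator at times $t\sim N^r$ with $r<1/18$. Duerinckx \cite{Due} obtained the nonlinear operator on a short time scale. In both works the distribution has no time to move, so the operator is evaluated at the initial data.

Two recent works reach $t\sim N$ for a tagged particle. Duerinckx and Le Bihan \cite{DLB} treat a truncated hierarchy, without screening and with an added velocity diffusion. Bodineau and Le Bris \cite{BLB} treat a background gas whose particles do not interact with each other. Both limits are linear equations of Landau type. For the well-posedness of the Euclidean equation, see \cite{DW,JN}.

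For dilute gases, the Boltzmann equation has been derived from deterministic dynamics \cite{Lan,DHM}. To our knowledge, Theorem \ref{thm:qual} is the first derivation of a nonlinear Lenard--Balescu evolution from a noiseless classical Hamiltonian system, in any geometry.

\subsubsection{Fast-Slow Systems}

Freezing the slow variable on short windows goes back to Khasminskii \cite{Kha}. From \cite{AB} we take the splitting of one equation into a slow mean and a fast remainder, and the averaging of the quadratic flux through the frozen linearized dynamics. That paper credits the linearization step to Debussche and Pappalettera \cite{DP}.

The closest deterministic result is due to Dolgopyat and Liverani \cite{DL}, who use the method of standard pairs \cite{Dol}. They couple a fixed number of negatively curved geodesic flows, send the coupling to zero, and obtain a diffusion for the energies. In \eqref{hamiltonian} the dimension tends to infinity while the total coupling of each particle stays of order one, which is the reason that screening appears. Canestrari, Liverani and Olla \cite{CLO} derive the heat equation for a harmonic chain driven by an external chaotic force. Chaubet, Han-Kwan and Rivi\`ere \cite{CHR} study the Vlasov equation in negative curvature. Chaotic maps with mean-field coupling are studied in \cite{BLS,Tan}.

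Several of our tools are borrowed. The Riccati equation for unstable subspaces is classical. Integration by parts with an unstable divergence is central to Ruelle's theory of linear response \cite{Rue}. Derivative bounds that gain powers of $1/N$ off the diagonal appear in \cite{Tan}. Obtaining moments and covariances from integration by parts is in the spirit of Stein's method and Malliavin calculus. Our main new estimate is the bound $N^{-1/2}$, uniform in time, on the unstable divergence of the $N$-particle flow.

\subsubsection{Physical Interpretation}

Formally, \eqref{LB} is the classical Lenard--Balescu equation for isotropic distributions, with the spherical mean of a plane wave replaced by $\Phi_n$. Two particles exchange energy through a mode $n$ at a common frequency $\omega$, and the other particles screen the exchange through $\varepsilon_n$. The usual formal derivation treats the fluctuations as a superposition of independent dressed particles \cite{Ros}. Proposition \ref{prop:chaos} below proves the independence that this picture assumes. It holds for observables composed with the forward free flow, and this selects the direction of time.

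\subsection{Outline}

From now on $\lambda\leq\lambda_0$, where $\lambda_0$ will be decreased finitely many times. Particle indices often carry a frame index of bounded range, which we suppress. Section \ref{sec:apriori} proves the following \textit{a priori} estimates.

\begin{proposition}\label{prop:apriori}
For every $t\geq0$ there are smooth vector fields $D_j=D_j^t$ and smooth functions $P_{ij}$ on $\Omega$ such that, for every observable $A$,
\begin{equation}\label{chain}
D_j\big[A(z_i(t))\big]=\delta_{ij}\,UA(z_i(t))+P_{ij}\cdot\nabla^cA(z_i(t)).
\end{equation}
Writing $\Delta_j=\operatorname{div}D_j$, we have, uniformly in $N$, $t$ and $j$,
\[
\sum_i|P_{ij}|\leq C,\qquad\|P_{jj}\|_4+\|\Delta_j\|_4\leq CN^{-1/2},\qquad\|Y_t(A)\|_4\leq C\|A\|_{C^k}.
\]
\end{proposition}

For Lipschitz $H:\Omega\to\R$ we have the integration by parts formula
\begin{equation}\label{ibp}
\E[D_jH]=-\E[\Delta_jH].
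\end{equation}
In place of conditioning on the past, we will test against random variables that are bounded in the norm
\[
[H]_t=\|H\|_\infty+N\max_j\|D^t_jH\|_\infty .
\]
The averaging window has length $T=c_1\log N$, where $c_1>0$ is a small constant chosen in Section \ref{sec:proof}. The next proposition is a form of molecular chaos.

\begin{proposition}\label{prop:chaos}
Let $\bar A_1=\bar A_2=0$, $0\leq u_2\leq u_1\leq T$ and $F_i=e^{u_iL}A_i$. For all $t\geq0$ and all Lipschitz $H$,
\[
\big|\E\big[\big(Y_t(F_1)Y_t(F_2)-\bar\mu_t(F_1F_2)\big)H\big]\big|\leq Ce^{-\gamma u_1/2}\|A_1\|_{C^{2k}}\|A_2\|_{C^{2k}}[H]_t .
\]
\end{proposition}

Section \ref{sec:frozen} solves the fast equation with frozen slow component. Together with Proposition \ref{prop:chaos}, this identifies the averaged flux.

\begin{proposition}\label{prop:flux}
For all $t\geq0$, smooth $\theta$ and Lipschitz $H$,
\[
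\big|\E\big[\big(\mathcal J^\theta_{t+T}-\LB(m_t,\theta)\big)H\big]\big|\leq CN^{-c}\|\theta\|_{C^{2k+1}}[H]_t .
\]
\end{proposition}

Section \ref{sec:averaged} treats the averaged equation. In Section \ref{sec:proof} we prove Propositions \ref{prop:chaos} and \ref{prop:flux}, and then the main results.

\section{Control of the Unstable Directions and \textit{a priori} Estimates}\label{sec:apriori}

\subsection{Horospherical Averages}

For $\xi\in C_c^\infty(\R^{d-1})$ and $\eta\in[0,1]$, let
\[
\Av^\eta_\xi F(g,E)=\int\xi(y)F(g\mathsf h_{\eta y},E)\,dy .
\]
Fix $\zeta\in C_c^\infty(\R^{d-1})$ with integral one, and set
\[
\Av=\Av^1_\zeta,\qquad\Av'=\Av^1_{y\zeta},\qquad\Bv=-\int_0^1\Av^\eta_{y\zeta}\,d\eta .
\]
The last two operators are $\R^{d-1}$-valued. We have $\partial_\eta\Av^\eta_\zeta F=U\cdot\Av^\eta_{y\zeta}F$ and $e^{uL}\Av=\Av_\zeta^{\exp(-su)}e^{uL}$. Integrating the first identity and differentiating the second at $u=0$ gives
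\begin{equation}\label{identities}
F=\Av F+U\cdot\Bv F,\qquad\Av LF-L\Av F=U\cdot(s\Av'F).
\end{equation}
The next lemma is deduced from \eqref{mixing} in Appendix \ref{app}.

\begin{lemma}\label{lem:horo}
There is $\gamma\in(0,\gamma_0s_-)$ such that, if $\bar A=0$, $u\geq0$ and $F=e^{uL}A$, then for every integer $r\geq0$,
\begin{gather}
\|\Av F\|_{C^r}+\|\Av'F\|_{C^r}\leq C_re^{-\gamma u}\|A\|_{C^{r+k_0}},\label{horo1}\\
\|\Bv F\|_{C^0}+\|\nabla^c\Bv F\|_{C^0}\leq Ce^{-\gamma u}\|A\|_{C^{k_0+1}},\label{horo2}\\
\|\nabla^cF\|_{C^0}\leq C(1+u)\|A\|_{C^1},\qquad\|F\|_{C^r}+\|\Bv F\|_{C^r}\leq C_re^{C_ru}\|A\|_{C^r}.\label{horo3}
\end{gather}
\end{lemma}

\subsection{The Unstable Frame}

Let $U_j$ be the field $U$ acting on the $j$-th factor of $\Omega$. Let $J^u_{ij}$ and $J^c_{ij}$ be the components of $U_jz_i(t)$ along $U$ and along $\nabla^c$. In a global frame, the columns of the matrix of the variational equation are the brackets of the frame with the vector field. We have
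\[
[U,L]=sU,\qquad[S,L]=-sS,\qquad[X,L]=[O,L]=0,\qquad[E_-\partial_E,L]=(E_-/s)X .
\]
Therefore $J^u(0)=\mathrm{Id}$, $J^c(0)=0$, and
\[
\dot J^u=\mathsf sJ^u+\lambda(R^{uu}J^u+R^{uc}J^c),\qquad\dot J^c=\mathsf CJ^c+\lambda(R^{cu}J^u+R^{cc}J^c).
\]
Here $\mathsf s=\operatorname{diag}(s_i)$ and $\mathsf C=\operatorname{diag}(\mathsf C_i)$, where $\mathsf C_i$ is a smooth function of $E_i$ alone. Since $E_-/s\leq s_-/2$, it satisfies $\langle\mathsf C_iv,v\rangle\leq\frac14s_-|v|^2$. The four remaining matrices are the blocks of
\begin{equation}\label{R}
R_{il}=\delta_{il}\sum_n\hat V_n\,\mu_t(w_n)\,\Pi_n(z_i)+\frac1N\sum_n\hat V_n\,\Xi_n(z_i)\otimes\nabla w_n(z_l),
\end{equation}
where $\Pi_n$ is the matrix of brackets of the frame with $\Xi_n$. Note that $\|\Pi_n\|_{C^2}+\|\Xi_n\|_{C^3}\leq C\|w_n\|_{C^4}$.

As long as $J^u$ is invertible on all of $\Omega$, define
\[
D_j=\sum_i\big((J^u)^{-1}\big)_{ij}U_i,\qquad P=J^c(J^u)^{-1},\qquad\Lambda=R^{uu}+R^{uc}P .
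\]
Then \eqref{chain} holds and $\dot J^u=(\mathsf s+\lambda\Lambda)J^u$. It follows that
\begin{align}
\dot P_{ij}&=(\mathsf C_i-s_j)P_{ij}+\lambda\big(R^{cu}+R^{cc}P-P\Lambda\big)_{ij},\label{riccati}\\
\dot D_j&=-s_jD_j-\lambda\sum_l\Lambda_{lj}D_l .\label{Ddot}
\end{align}

We measure the present and past size of the force by
\[
\phi_t=\sum_n|\hat V_n|\,\|w_n\|_{C^4}|\mu_t(w_n)|,\qquad\sigma_t=\sup_{0\leq t'\leq t}e^{-s_-(t-t')/4}\big(N^{-1/2}+\phi_{t'}\big).
\]
Thus $N^{-1/2}\leq\sigma_t\leq C$. For a nonempty list $\mathbf i$ of particle indices, let $\#\mathbf i$ be the number of distinct entries, and set
\[
\varpi_t(\mathbf i)=\begin{cases}\sigma_t,&\#\mathbf i=1,\\N^{1-\#\mathbf i},&\#\mathbf i\geq2.\end{cases}
\]
For lists of bounded length,
\begin{equation}\label{algebra}
\varpi_t(\mathbf i)\varpi_t(\mathbf j)\leq C\varpi_t(\mathbf i,\mathbf j)\ \text{ if $\mathbf i$ and $\mathbf j$ share an entry},\qquad\sum_l\varpi_t(\mathbf i,l)\varpi_t(l,\mathbf j)\leq C\varpi_t(\mathbf i,\mathbf j).
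\end{equation}
The first bound follows from $\#(\mathbf i,\mathbf j)\leq\#\mathbf i+\#\mathbf j-1$ and $\sigma_t\leq C$. It also controls the boundedly many terms of the sum in which $l$ belongs to $\mathbf i$ or $\mathbf j$. The other terms add up to at most $N^{1-\#\mathbf i-\#\mathbf j}\leq\varpi_t(\mathbf i,\mathbf j)$.

For an array $Z=(Z_{\mathbf i})$ of functions on $\Omega$, let $\tn{Z}_t=\sup_\Omega\max_{\mathbf i}|Z_{\mathbf i}|/\varpi_t(\mathbf i)$. We write $DZ$ for the array $(D_lZ_{\mathbf i})$, which has one more index.

\begin{lemma}\label{lem:frame}
The matrix $J^u$ is invertible for all $t\geq0$. Moreover,
\[
\sum_{r=0}^2\tn{D^rP}_t\leq C\lambda,\qquad\sum_{r=0}^2\tn{D^r\Lambda}_t\leq C .
\]
\end{lemma}

\begin{proof}
View $R$ as a function of $(z_1,\dots,z_N)$. For $r\leq2$ we have
\[
|\nabla_{l_1}\cdots\nabla_{l_r}R_{il}|\leq C\varpi_t(i,l,l_1,\dots,l_r).
\]
Indeed, if all derivatives in the first term of \eqref{R} fall on $\Pi_n$, then all indices coincide and the term is at most $C\phi_t$. Every other term is at most $C/N$, and vanishes unless the indices take at most two values.

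Let $\mathcal N(t)=\sum_{r\leq2}\tn{D^rP}_t$. This function is continuous and $\mathcal N(0)=0$. Suppose that $\mathcal N\leq1$ on $[0,t]$. By \eqref{chain} and \eqref{algebra}, the arrays $D^rR$ and $D^r\Lambda$ have norm at most $C$ for $r\leq2$. Since $s_i$ and $\mathsf C_i$ depend only on $E_i$, and $UE=0$, their first and second $D$-derivatives have norm at most $C\mathcal N$.

Let $\mathcal E^{(0)}$ be the last term of \eqref{riccati}. By \eqref{Ddot},
\begin{align*}
\tfrac{d}{dt}D_lP_{ij}&=(\mathsf C_i-s_j-s_l)D_lP_{ij}+\mathcal E^{(1)}_{ijl},\\
\tfrac{d}{dt}D_hD_lP_{ij}&=(\mathsf C_i-s_j-s_l-s_h)D_hD_lP_{ij}+\mathcal E^{(2)}_{ijlh},
\end{align*}
where
\begin{align*}
\mathcal E^{(1)}_{ijl}&=\big(D_l(\mathsf C_i-s_j)\big)P_{ij}+D_l\mathcal E^{(0)}_{ij}-\lambda\sum_{l'}\Lambda_{l'l}D_{l'}P_{ij},\\
\mathcal E^{(2)}_{ijlh}&=\big(D_h(\mathsf C_i-s_j-s_l)\big)D_lP_{ij}+D_h\mathcal E^{(1)}_{ijl}-\lambda\sum_{l'}\Lambda_{l'h}D_{l'}D_lP_{ij}.
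\end{align*}
No factor is differentiated more than twice. Each term either contains $\lambda$ or is a product of two arrays of norm at most $C\mathcal N$. Hence \eqref{algebra} gives $\tn{\mathcal E^{(r)}}\leq C(\lambda+\mathcal N^2)$ for $r\leq2$.

The linear parts of the three equations contract at rate at least $\frac34s_-$, while $\varpi_{t'}\leq e^{s_-(t-t')/4}\varpi_t$ for $t'\leq t$. Duhamel's formula yields
\[
\mathcal N(t)\leq C\int_0^te^{-s_-(t-t')/2}\big(\lambda+\mathcal N(t')^2\big)dt' .
\]
For small $\lambda_0$, a continuity argument gives $\mathcal N\leq C\lambda$. Finally, $\det J^u=\exp\int_0^t\operatorname{tr}(\mathsf s+\lambda\Lambda)$ cannot reach zero in finite time, so the bounds hold for all $t$.
\end{proof}

In particular,
\begin{equation}\label{columns}
\sum_i|P_{ij}|\leq C\lambda,\qquad|P_{jj}|\leq C\lambda\sigma_t,\qquad\sum_l\|\Lambda_{lj}\|_\infty\leq C .
\end{equation}

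\begin{lemma}\label{lem:mult}
The norm $[H]_t$ is submultiplicative, and it is nonincreasing in $t$ for fixed $H$. If $\Psi$ is Lipschitz on $(\Pm(I),W_1)$, then $[\Psi(m_t)]_t\leq\sup|\Psi|+C\operatorname{Lip}\Psi$.
\end{lemma}

\begin{proof}
The first claim is Leibniz' rule. For the second, apply \eqref{Ddot} to $H$ at a point of differentiability. By \eqref{columns}, $\max_j|D_jH|$ does not increase once $C\lambda_0\leq s_-$. The third follows from
\[
|D_j\Psi(m_t)|\leq\frac{\operatorname{Lip}\Psi}{N}\sum_i|D_jE_i(t)|
\]
together with \eqref{chain} and \eqref{columns}.
\end{proof}

\subsection{Bounds on the Divergence and the Fast Variable}

Lemma \ref{lem:frame} alone gives only $\Delta_j=O(\lambda)$. The gain of $N^{-1/2}$ comes from cancellation between particles, which the next lemma detects. Let $\mathsf d(t)=\max_j\|\Delta_j\|_4$.

\begin{lemma}\label{lem:moment}
Let $Z=\sum_lD_l\xi_l+Z'$, where $\xi_l$ and $Z'$ are smooth on $\Omega$. Suppose that $\sum_l\|\xi_l\|_\infty\leq\kappa_1$ and $\sum_l|\xi_l||D_lZ|\leq\kappa_2^2$. Then
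\[
\|Z\|_4\leq2\kappa_2+\kappa_1\mathsf d(t)+\|Z'\|_4 .
\]
\end{lemma}

\begin{proof}
By \eqref{ibp} and H\"older's inequality,
\[
\E Z^4=\E[Z'Z^3]-\sum_l\E\big[\xi_l(3Z^2D_lZ+\Delta_lZ^3)\big]\leq3\kappa_2^2\|Z\|_4^2+\big(\kappa_1\mathsf d(t)+\|Z'\|_4\big)\|Z\|_4^3 .
\]
Divide by $\|Z\|_4^2$ and solve the quadratic inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
Let $\mathcal Y$ be the supremum of $\|Y_t(A)\|_4$ over $t\geq0$ and $\|A\|_{C^k}\leq1$. It is finite, since $\mathcal Y\leq2\sqrt N$.

\textit{Step 1: the force.} By the definition of $\phi_t$ and \eqref{fast}, we have $\|\phi_t\|_4+\|\dot\phi_t\|_4\leq CN^{-1/2}\mathcal Y$ for almost every $t$. Also,
\[
\sigma_t\leq N^{-1/2}+\phi_t+\int_0^te^{-s_-(t-t')/4}|\dot\phi_{t'}|\,dt' .
\]
Hence
\begin{equation}\label{sigma}
\|\sigma_t\|_4\leq CN^{-1/2}(1+\mathcal Y).
\end{equation}

\textit{Step 2: the divergence.} We have $\Delta_j(0)=0$. Taking the divergence of \eqref{Ddot} gives
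\begin{equation}\label{div}
\dot\Delta_j=-s_j\Delta_j-\lambda\sum_l\Lambda_{lj}\Delta_l-D_js_j-\lambda D_j\Lambda_{jj}-\lambda\Theta_j,\qquad\Theta_j\coloneqq\sum_{l\neq j}D_l\Lambda_{lj}.
\end{equation}
By Lemma \ref{lem:frame}, $|D_js_j|+\lambda|D_j\Lambda_{jj}|\leq C\lambda\sigma_t$. For $l\neq j$, the same lemma gives $|\Lambda_{lj}|\leq C/N$ and
\[
|D_l\Theta_j|\leq|D_lD_l\Lambda_{lj}|+\sum_{h\neq j,l}|D_lD_h\Lambda_{hj}|\leq\frac CN+N\cdot\frac C{N^2}.
\]
Lemma \ref{lem:moment} applies to $\Theta_j$ with $\kappa_1=C$ and $\kappa_2=CN^{-1/2}$. Thus $\|\Theta_j\|_4\leq CN^{-1/2}+C\mathsf d(t)$. Duhamel's formula in \eqref{div} and \eqref{sigma} now give
\[
\sup_{[0,t]}\mathsf d\leq C\lambda\Big(\sup_{[0,t]}\mathsf d+N^{-1/2}(1+\mathcal Y)\Big).
\]
The supremum is finite by compactness, so it can be absorbed. Together with \eqref{columns}, this yields
\begin{equation}\label{divbound}
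\mathsf d(t)+\max_j\|P_{jj}\|_4\leq C\lambda N^{-1/2}(1+\mathcal Y).
\end{equation}

\textit{Step 3: unstable derivatives.} Let $B$ be an $\R^{d-1}$-valued observable. Since $\overline{U\cdot B}=0$, \eqref{chain} gives
\begin{equation}\label{YUB}
Y_t(U\cdot B)=N^{-1/2}\sum_j\Big(D_j\cdot\big[B(z_j)\big]-P_{jj}\cdot\nabla^cB(z_j)\Big).
\end{equation}
Moreover $|D_jY_t(U\cdot B)|\leq CN^{-1/2}\|B\|_{C^2}$ by \eqref{columns}. We apply Lemma \ref{lem:moment} with $\xi_j=N^{-1/2}B(z_j)$ and use \eqref{divbound} to get
\begin{equation}\label{UBbound}
\|Y_t(U\cdot B)\|_4\leq C(1+\lambda\mathcal Y)\|B\|_{C^2}.
\end{equation}

\textit{Step 4: general observables.} Since $Y_t(A)=Y_t(A-\bar A)$, it suffices to treat $\bar A=0$ and $\|A\|_{C^k}\leq1$. Set $A_u=\Av e^{uL}A$ and $B_u=s\Av'e^{uL}A$. By \eqref{identities} and \eqref{horo1},
\[
A=A_0+U\cdot\Bv A,\qquad\partial_uA_u-LA_u=U\cdot B_u,\qquad\|A_u\|_{C^2}+\|B_u\|_{C^2}\leq Ce^{-\gamma u}.
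\]
Differentiating $u\mapsto Y_{t-u}(A_u)$ with \eqref{fast} and integrating, we find
\[
Y_t(A)=Y_t(U\cdot\Bv A)+Y_0(A_t)-\int_0^tY_{t-u}(U\cdot B_u)\,du+\lambda\sum_n\hat V_n\int_0^tY_{t-u}(w_n)\,\mu_{t-u}(\Xi_nA_u)\,du .
\]
The term $Y_0(A_t)$ is a normalized sum of independent, centered, bounded variables, so it is bounded in $L^4$. In the last term we use $|\mu_{t-u}(\Xi_nA_u)|\leq Cn^Ce^{-\gamma u}$. The other two terms are controlled by \eqref{UBbound}. Hence $\mathcal Y\leq C+C\lambda\mathcal Y$, and $\mathcal Y\leq C$ for small $\lambda_0$. The remaining claims are \eqref{columns} and \eqref{divbound}.
\end{proof}

Since $|\dot E_j|\leq C\phi_t$, we also obtain
\begin{equation}\label{slowvar}
\|W_1(m_{t+r},m_t)\|_4\leq CrN^{-1/2},\qquad\|\mathcal J^\theta_t\|_2\leq C\|\theta\|_{C^{k+1}}.
\end{equation}

\section{Analysis of the Fast Variable with Frozen Energy Distribution}\label{sec:frozen}

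In this section we replace $\mu_t$ in \eqref{fast} by the measure $A\mapsto\langle m,\bar A\rangle$, with $m\in\Pm(I)$ fixed. The modes $n$ then decouple. Define
\[
K_n^\theta[m](u)=\lambda\hat V_n\big\langle m,\dd\big(\theta'\partial_u^2c_n(\cdot,u)\big)\big\rangle .
\]

\begin{lemma}\label{lem:response}
For all $l,n\geq1$ and $u\geq0$,
\[
\lambda\hat V_l\big\langle m,\overline{\Xi_le^{uL}w_n}\big\rangle=\delta_{ln}K_n[m](u),\qquad\lambda\hat V_l\big\langle m,\overline{\Xi_le^{uL}(\theta'Lw_n)}\big\rangle=\delta_{ln}K^\theta_n[m](u).
\]
\end{lemma}

\begin{proof}
Let $A$ be a function of $(x,p)$, and let $h(E)$ be a test function. The fields $\Xi_l$ and $L$ preserve the Liouville measure, and $\Xi_lE=-Lw_l$. Therefore, integrating against this measure,
\[
\int h\,\Xi_lA=\int h'A\,Lw_l=-\int h'w_l\,LA .
\]
This says that $\overline{\Xi_lA}=\dd\,\overline{w_lLA}$. Now apply \eqref{corr}.
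\end{proof}

The two factors of the flux \eqref{slow} therefore obey, in the frozen system, the Volterra equations
\begin{equation}\label{volterra}
\rho=G+K_n*\rho,\qquad\jmath=G^\theta+K_n^\theta*\rho .
\end{equation}
Here $G$ and $G^\theta$ are the contributions of the free flow, and $*$ is convolution on $[0,\infty)$. The solution is
\[
\rho=\mathcal R_n*G,\qquad\jmath=G^\theta+\ell_n*G,
\]
where $\mathcal R_n=\delta_0+r_n(u)\,du$, $r_n=\sum_{i\geq1}K_n^{*i}$ and $\ell_n=K_n^\theta*\mathcal R_n$.

When $m=m_t$, these kernels are random. By \eqref{corr_decay}, (A2) and Lemma \ref{lem:mult}, we may choose $\lambda_0$ so that $[K_n(u)]_t\leq\frac\gamma2e^{-\gamma u}$ for all $n$. Summing the series in the submultiplicative norm gives, uniformly in $n$,
\begin{equation}\label{resolvent}
[r_n(u)]_t\leq\tfrac\gamma2e^{-\gamma u/2},\qquad[K_n^\theta(u)]_t+[\ell_n(u)]_t\leq C\|\theta\|_{C^3}e^{-\gamma u/2}.
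\end{equation}

Suppose that $G$ and $G^\theta$ have the covariances of independent free particles. Then the stationary covariance of $\rho$ and $\jmath$ is
\begin{equation}\label{In}
\mathcal I_n(m,\theta)\coloneqq\int_{[0,\infty)}\mathcal R_n(du)\Big(\big\langle m,\theta'\partial_uc_n(\cdot,u)\big\rangle+\int_0^\infty\ell_n(u')\big\langle m,c_n(\cdot,u-u')\big\rangle du'\Big).
\end{equation}
We take \eqref{In} as a definition. It will be derived from the particle system in Section \ref{sec:proof}.

\begin{proposition}\label{prop:identify}
For all $m\in\Pm(I)$ and smooth $\theta$, we have $-\lambda\sum_n\hat V_n\,\mathcal I_n(m,\theta)=\LB(m,\theta)$.
\end{proposition}

\begin{proof}
Drop the index $n$, and write $\tilde h(\omega)=\int_0^\infty h(u)e^{i\omega u}du$. Then $\tilde{\mathcal R}=1/\varepsilon$ and $\tilde\ell=\tilde K^\theta/\varepsilon$. Insert \eqref{corr} in \eqref{In} and take real parts, which is allowed because $\mathcal I$ is real:
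\[
\mathcal I=\int_\R\frac{\omega\,\langle m,\theta'\Sigma\rangle\operatorname{Im}\varepsilon+\langle m,\Sigma\rangle\operatorname{Re}\tilde K^\theta}{|\varepsilon|^2}\,d\omega .
\]
Since $c$ is even in $u$,
\[
\int_0^\infty\sin(\omega u)\,\partial_uc\,du=-\pi\omega\Sigma,\qquad\int_0^\infty\cos(\omega u)\,\partial_u^2c\,du=-\pi\omega^2\Sigma .
\]
Hence $\operatorname{Im}\varepsilon=\pi\lambda\hat V\omega\langle m,\dd\Sigma\rangle$ and $\operatorname{Re}\tilde K^\theta=-\pi\lambda\hat V\omega^2\langle m,\dd(\theta'\Sigma)\rangle$. It follows that
\[
-\lambda\hat V\mathcal I=\pi\lambda^2\hat V^2\int_\R\frac{\omega^2}{|\varepsilon|^2}\Big(\langle m,\dd(\theta'\Sigma)\rangle\langle m,\Sigma\rangle-\langle m,\theta'\Sigma\rangle\langle m,\dd\Sigma\rangle\Big)d\omega .
\]
Sum over $n$ and compare with \eqref{kernel}.
\end{proof}

\section{Analysis of the Averaged Equation}\label{sec:averaged}

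Write $\LB(m,\theta)=\langle m,\mathcal G_m\theta\rangle$, where $\mathcal G_m\theta=a_m\theta''+b_m\theta'$ and
\[
a_m=\int\mathcal Q[m]\,m(dE_*)\geq0,\qquad b_m=\int(\dd-\dd_*)\mathcal Q[m]\,m(dE_*).
\]
For an integer $q\geq3$, equip $H^q(\R)$ with the norm $(\int\varphi^2+|\varphi^{(q)}|^2)^{1/2}$, and equip $H^{-q}$ with the dual norm. The coefficients are smooth on $\R$ and supported in $I$. By \eqref{corr_decay} and the bound $|\varepsilon_n|\geq\frac12$,
\begin{equation}\label{coeff}
\|a_m\|_{C^r}+\|b_m\|_{C^r}\leq C_r,\qquad\|a_m-a_{m'}\|_{C^0}+\|b_m-b_{m'}\|_{C^0}\leq C_q\|m-m'\|_{H^{-q}}.
\end{equation}
Sobolev embedding and mollification of Lipschitz functions give
\begin{equation}\label{metrics}
\|m-m'\|_{H^{-q}}\leq C_qW_1(m,m'),\qquad W_1(m,m')\leq C_q\|m-m'\|_{H^{-q}}^{1/q}.
\end{equation}

\begin{proposition}\label{prop:wp}
Let $q\geq3$. For $m,m',\nu,\nu'\in\Pm(I)$,
\begin{equation}\label{monotone}
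\big(\nu-\nu',\,\mathcal G_m^*\nu-\mathcal G_{m'}^*\nu'\big)_{H^{-q}}\leq C_q\|\nu-\nu'\|_{H^{-q}}\big(\|\nu-\nu'\|_{H^{-q}}+\|m-m'\|_{H^{-q}}\big).
\end{equation}
Equation \eqref{LB} has a unique global solution $\Sg_\tau m$ for each $m\in\Pm(I)$. It conserves the mean energy, and
\begin{equation}\label{lipschitz}
\|\Sg_\tau m-\Sg_\tau m'\|_{H^{-q}}\leq e^{C_q\tau}\|m-m'\|_{H^{-q}}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\varphi\in H^q$ be the Riesz representative of $\nu-\nu'$. Since $\nu-\nu'\in H^{-1}$, we have $\varphi\in H^{2q-1}\subset H^{q+2}$. The left side of \eqref{monotone} equals
\[
(\varphi,\mathcal G_m\varphi)_{H^q}+\langle\nu',(\mathcal G_m-\mathcal G_{m'})\varphi\rangle .
\]
The second term is controlled by \eqref{coeff} and the embedding $H^q\subset C^2$. Leibniz' rule and integration by parts show that the first equals $-\int a_m|\varphi^{(q+1)}|^2+O(\|\varphi\|_{H^q}^2)$. This proves \eqref{monotone}, and hence \eqref{lipschitz} and uniqueness.

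For existence, take a continuous curve $\tilde\nu_\tau$ in $\Pm(I)$. Since $a_{\tilde\nu_\tau}$ is nonnegative and bounded in $C^2(\R)$, its square root is Lipschitz. So there is a diffusion with generator $\mathcal G_{\tilde\nu_\tau}$ and initial law $m$, and it stays in $I$. Let $\nu_\tau$ be its law. By \eqref{monotone}, the map $\tilde\nu\mapsto\nu$ is a contraction for the uniform $H^{-q}$ distance, on a time interval that does not depend on $m$. Iterating gives a global solution. Finally, $\LB(m,E)=0$ because $\mathcal Q[m]$ is symmetric.
\end{proof}

The next result is needed only for Corollary \ref{cor}. Set $\Ent(m)=\int f\log f\,\varrho\,dE\geq0$ if $m=f\varrho\,dE$, and $\Ent(m)=\infty$ otherwise. The sets $\Pm_h=\{\Ent\leq h\}$ are compact.

\begin{proposition}\label{prop:H}
Suppose that $V\not\equiv0$. For every $h<\infty$,
\[
\lim_{\mathcal T\to\infty}\ \sup_{m\in\Pm_h}\ \frac1{\mathcal T}\int_0^{\mathcal T}W_1\big(\Sg_\tau m,\mathcal M_{\langle m,E\rangle}\big)\,d\tau=0 .
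\]
\end{proposition}

\begin{proof}
Each element of $\Pm_h$ is a limit of elements of $\Pm_{h+1}$ whose densities are smooth and positive on $I$. By \eqref{lipschitz}, it suffices to treat such data.

We claim that their solutions remain smooth and positive on $I$. Extend the density of $m$ to a function in $C_c^\infty(\R)$, and evolve it by the linear operator $\mathcal G^*_{\Sg_\tau m}$. The integration by parts above also gives $H^q$ estimates for this operator, for every $q$. So a smooth solution exists, by vanishing viscosity. The coefficients vanish to infinite order at $\partial I$, so its restriction to $I$ is again a weak solution. By the linear $H^{-q}$ estimate, this restriction is $\Sg_\tau m$. The boundary values are constant in time, and positivity follows from the maximum principle.

We may now differentiate the entropy. With $\nu=\Sg_\tau m=f\varrho\,dE$ and $v=\partial_E\log f$,
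\[
\frac{d}{d\tau}\Ent(\nu)=-\frac12\iint\mathcal Q[\nu]\,(v-v_*)^2\,d\nu\,d\nu_* .
\]
Choose $n$ with $\hat V_n\neq0$. The Fourier transform of $\Phi_n$ is nonnegative, real analytic and not identically zero, so it is positive almost everywhere. By continuity on $I^2$, we get $\mathcal Q[\nu]\geq c\lambda^2\chi^2\chi_*^2$. Hence
\begin{equation}\label{dissipation}
\int_0^\infty\mathcal D(\Sg_\tau m)\,d\tau\leq\frac{C(h+1)}{\lambda^2},\qquad\mathcal D(\nu)\coloneqq\langle\nu,\chi^2\rangle\min_{\beta\in\R}\int\chi^2(v+\beta)^2d\nu .
\end{equation}

Suppose that $\nu_i\in\Pm_{h+1}$ have smooth positive densities $f_i$, that $\nu_i\to\nu$, and that $\mathcal D(\nu_i)\to0$. Then $\nu$ has a density $f$, so $\langle\nu,\chi^2\rangle>0$. By Cauchy--Schwarz, $\chi(f_i'+\beta_if_i)\to0$ in $L^1$ for some $\beta_i\in\R$. Testing against an interior test function $\varphi$ with $\int\varphi f\neq0$ shows that $\beta_i$ converges to some $\beta$. Thus $f'+\beta f=0$, which means that $\nu=\mathcal M_{\langle\nu,E\rangle}$.

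By compactness, for each $\epsilon>0$ the functional $\mathcal D$ is bounded below by a positive constant on those smooth positive $\nu\in\Pm_{h+1}$ with $W_1(\nu,\mathcal M_{\langle\nu,E\rangle})\geq\epsilon$. By \eqref{dissipation}, the time that $\Sg_\tau m$ spends in this set is bounded uniformly in $m$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{Proof of Key Propositions}

\begin{proof}[Proof of Proposition \ref{prop:chaos}]
We may assume that the three norms on the right equal one, and we drop the time $t$. Let $B=\Bv F_1$ and $\mathsf y=\|Y(F_2)\|_2$. By \eqref{identities}, \eqref{YUB} and \eqref{ibp},
\begin{align*}
\E[Y(F_1)Y(F_2)H]={}&\E[Y(\Av F_1)Y(F_2)H]\\
&-N^{-1/2}\sum_j\E\big[\big(\Delta_j\cdot B(z_j)+P_{jj}\cdot\nabla^cB(z_j)\big)Y(F_2)H\big]\\
&-N^{-1/2}\sum_j\E\big[Y(F_2)\,B(z_j)\cdot D_jH\big]\\
&-N^{-1/2}\sum_j\E\big[H\,B(z_j)\cdot D_jY(F_2)\big].
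\end{align*}
By Proposition \ref{prop:apriori}, \eqref{horo1} and \eqref{horo2}, each of the first three terms is $O(e^{-\gamma u_1}\mathsf y)$. For the last term, \eqref{chain} gives
\[
D_jY(F_2)=N^{-1/2}\Big(UF_2(z_j)+\sum_iP_{ij}\cdot\nabla^cF_2(z_i)\Big).
\]
The sum over $i$ contains no unstable derivative, so it is $O(1+u_2)$ by \eqref{horo3}. The last term therefore equals
\[
-\E[H\mu(B\cdot UF_2)]+O\big((1+u_2)e^{-\gamma u_1}\big).
\]

By Proposition \ref{prop:apriori} and \eqref{horo3}, replacing $\mu$ by $\bar\mu$ costs at most
\[
CN^{-1/2}\|B\cdot UF_2\|_{C^k}\leq CN^{-1/2}e^{Cu_1}.
\]
For small $c_1$ this is at most $Ce^{-\gamma u_1}$. Integrating by parts on each energy shell,
\[
-\bar\mu(B\cdot UF_2)=\bar\mu\big((F_1-\Av F_1)F_2\big)=\bar\mu(F_1F_2)+O(e^{-\gamma u_1}).
\]
Altogether,
\begin{equation}\label{chaos_y}
\big|\E\big[(Y(F_1)Y(F_2)-\bar\mu(F_1F_2))H\big]\big|\leq Ce^{-\gamma u_1}(1+u_2+\mathsf y).
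\end{equation}
Applying \eqref{chaos_y} with $F_1$ replaced by $F_2$ and $H=1$ gives $\mathsf y^2\leq C(1+\mathsf y)$. So $\mathsf y\leq C$, and the proposition follows from \eqref{chaos_y} because $u_2\leq u_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flux}]
Normalize $\|\theta\|_{C^{2k+1}}=[H]_t=1$. We fix $n$ and allow constants to grow polynomially in $n$, which is harmless by (A2). For $v\in[0,T]$, set
\begin{align*}
\rho(v)&=Y_{t+v}(w_n),&G(v)&=Y_t(e^{vL}w_n),\\
\jmath(v)&=Y_{t+v}(\theta'Lw_n),&G^\theta(v)&=Y_t\big(e^{vL}(\theta'Lw_n)\big).
\end{align*}

\textit{Step 1: linearization and freezing.} For $\bar A=0$, Duhamel's formula for \eqref{fast} reads
\begin{equation}\label{duhamel}
Y_{t+v}(A)=Y_t(e^{vL}A)+\lambda\sum_l\hat V_l\int_0^vY_{t+v-u}(w_l)\,\mu_{t+v-u}(\Xi_le^{uL}A)\,du .
\end{equation}
For $0\leq r\leq T$ and any observable $F$, Proposition \ref{prop:apriori} and \eqref{slowvar} give
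\[
\|(\mu_{t+r}-\bar\mu_t)(F)\|_4\leq C(1+T)N^{-1/2}\|F\|_{C^k}.
\]
By H\"older's inequality and \eqref{horo3}, replacing $\mu_{t+v-u}$ by $\bar\mu_t$ in \eqref{duhamel} makes an $L^2$ error of at most $CN^{-1/2}e^{CT}\|A\|_{C^{k+1}}$. We fix $c_1$ so small that $e^{CT}\leq N^{1/4}$ here.

By Lemma \ref{lem:response}, $\rho$ and $\jmath$ satisfy \eqref{volterra} with $m=m_t$, up to $L^2$ errors $O(N^{-1/4})$ that are uniform on $[0,T]$. Using the deterministic bounds \eqref{resolvent}, we solve these equations and obtain, in $L^2$,
\begin{align*}
\rho(T)&=\int_{[0,T]}\mathcal R_n(du)\,G(T-u)+O(N^{-1/4}),\\
\jmath(T)&=G^\theta(T)+\int_0^T\ell_n(u')\,G(T-u')\,du'+O(N^{-1/4}).
\end{align*}
Both $\rho(T)$ and $\jmath(T)$ are bounded in $L^2$. Hence the two errors contribute $O(N^{-1/4})$ to $\E[\rho(T)\jmath(T)H]$.

\textit{Step 2: averaging.} Multiply the two main terms. To each product of free fields we apply Proposition \ref{prop:chaos}, with $H$ replaced by its product with the kernels $r_n(u)$ and $\ell_n(u')$ that occur. The norms of these multipliers are bounded by \eqref{resolvent} and Lemma \ref{lem:mult}. In view of \eqref{corr}, the effect is to replace
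\[
G(T-u)G^\theta(T)\ \text{ by }\ \langle m_t,\theta'\partial_uc_n(\cdot,u)\rangle,\qquad G(T-u)G(T-u')\ \text{ by }\ \langle m_t,c_n(\cdot,u-u')\rangle .
\]
In each case the larger of the two times is at least $T-u$. So the total error is at most
\[
Ce^{-\gamma T/2}+C\int_0^Te^{-\gamma u/2}e^{-\gamma(T-u)/2}du=C(1+T)e^{-\gamma T/2}.
\]
Extending the integrals in $u$ and $u'$ to infinity costs another $Ce^{-\gamma T/2}$, and produces \eqref{In}. Thus
\[
\big|\E\big[\big(\rho(T)\jmath(T)-\mathcal I_n(m_t,\theta)\big)H\big]\big|\leq Cn^CN^{-c}.
\]
Multiply by $\lambda|\hat V_n|$, sum over $n$, and use Proposition \ref{prop:identify}.
\end{proof}

\subsection{Rate of Convergence and Thermalization}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:qual}]
Take $q=k+3$, and write
\[
t=t_1+N\tau,\qquad\nu_\tau=\Sg_\tau m_{t_1},\qquad y_\tau=m_t-\nu_\tau .
\]
By \eqref{slow} and Plancherel's theorem,
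\begin{equation}\label{energy}
\frac12\frac d{d\tau}\|y_\tau\|_{H^{-q}}^2=\big(y_\tau,\mathcal G^*_{m_t}m_t-\mathcal G^*_{\nu_\tau}\nu_\tau\big)_{H^{-q}}+\frac1{2\pi}\int_\R\sum_\theta\frac{\langle y_\tau,\theta\rangle\big(\mathcal J_t^\theta-\LB(m_t,\theta)\big)}{1+\xi^{2q}}\,d\xi ,
\end{equation}
where $\theta$ runs over $\cos(\xi E)$ and $\sin(\xi E)$. By \eqref{monotone}, the first term is at most $C\|y_\tau\|^2_{H^{-q}}$. By \eqref{slowvar}, the second term always has expectation at most $C$. We use this crude bound for $\tau\leq T/N$.

For $\tau\geq T/N$, put $t_0=t-T\geq t_1$. In the second term we replace $\LB(m_t,\theta)$ by $\LB(m_{t_0},\theta)$, and we replace $\langle y_\tau,\theta\rangle$ by
\[
H=\langle m_{t_0},\theta\rangle-\langle\Sg_\tau m_{t_1},\theta\rangle .
\]
By \eqref{slowvar} and \eqref{coeff}, this changes the expectation of the numerator by at most $CTN^{-1/2}(1+|\xi|)^{k+2}$.

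By \eqref{metrics} and \eqref{lipschitz}, both used in $H^{-3}$, the map $m\mapsto\langle\Sg_\tau m,\theta\rangle$ is $W_1$-Lipschitz with constant $Ce^{C\tau}\|\theta\|_{C^3}$. Since $[\,\cdot\,]_{t_0}\leq[\,\cdot\,]_{t_1}$, Lemma \ref{lem:mult} gives $[H]_{t_0}\leq Ce^{C\tau}(1+|\xi|)^3$. Proposition \ref{prop:flux} at time $t_0$ now bounds the expectation of the numerator in \eqref{energy} by
\[
Ce^{C\tau}N^{-c}(1+|\xi|)^{2k+4}.
\]
This is integrable against $(1+\xi^{2q})^{-1}$. Since $y_0=0$, Gr\"onwall's inequality gives
\[
\E\|y_\tau\|^2_{H^{-q}}\leq Ce^{C\tau}N^{-c}.
\]

By \eqref{slowvar} and the choice of $q$, we also have $\E\|\partial_\tau y_\tau\|^2_{H^{-q}}\leq C$. Hence
\[
\E\sup_{\tau\leq\mathcal T}\|y_\tau\|_{H^{-q}}^2\leq2\int_0^{\mathcal T}\E\big[\|y_\tau\|_{H^{-q}}\|\partial_\tau y_\tau\|_{H^{-q}}\big]d\tau\leq Ce^{C\mathcal T}N^{-c/2}.
\]
Together with \eqref{metrics}, this proves \eqref{rate} with a smaller $c$. Theorem \ref{thm:qual} follows from the case $t_1=0$ and \eqref{lipschitz}.
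\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
All the preceding estimates hold conditionally on the initial energies. The conserved quantity $\mathcal H_N/N$ equals
\[
\langle m_t,E\rangle+\frac\lambda{2N}\sum_n\hat V_nY_t(w_n)^2 .
\]
By Proposition \ref{prop:apriori} and the law of large numbers, $\sup_t\E|\langle m_t,E\rangle-\bar E|\to0$.

Consider the normalized Liouville measure on $\{E_1,\dots,E_N\in I\}$, under which the energies are i.i.d.\ with law $\varrho\,dE$. The initial law has density at most $e^{h_0N}$ with respect to it, for some $h_0$. By Liouville's theorem, the same holds at all times. Let $h=h_0+1$. Sanov's theorem \cite[Theorem 6.2.10]{DZ} bounds the Liouville measure of the event that the empirical measure lies in a closed set $\mathcal C$ by $\exp(-N\inf_{\mathcal C}\Ent+o(N))$. Hence, for each $\epsilon>0$,
\[
\sup_{t\geq0}\mathbb P\big(W_1(m_t,\Pm_h)\geq\epsilon\big)\leq e^{-N+o(N)} .
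\]

We combine these two facts with Theorem \ref{thm:main} and \eqref{lipschitz}. For each fixed $\mathcal T$, we obtain
\[
\limsup_{N\to\infty}\ \sup_{t_1\geq0}\ \frac1{N\mathcal T}\int_{t_1}^{t_1+N\mathcal T}\E\,W_1(m_t,\mathcal M_{\bar E})\,dt\leq\sup_{m\in\Pm_h}\frac1{\mathcal T}\int_0^{\mathcal T}W_1\big(\Sg_\tau m,\mathcal M_{\langle m,E\rangle}\big)d\tau .
\]
Cover $[0,t_N]$ by consecutive intervals of length $N\mathcal T$. Letting $N\to\infty$ and then $\mathcal T\to\infty$, the result follows from Proposition \ref{prop:H}.
\end{proof}

\appendix
\section{Appendix: Estimates on Horospherical Averages}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:horo}]
We first show that there is $\gamma_1\in(0,\min\{1,\gamma_0\})$ such that, for $\xi\in C_c^\infty(\R^{d-1})$, $\eta\in(0,1]$ and $\bar A=0$,
\begin{equation}\label{equi}
\|\Av^\eta_\xi e^{uL}A\|_{C^0}\leq C_\xi\big(\eta e^{s_-u}\big)^{-\gamma_1}\|A\|_{C^{k_0}}.
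\end{equation}
We use the thickening argument of Margulis; see \cite{KM}. Fix $E$, put $r=su$, and first let $\eta=1$. After a partition of unity and a change of base point, $\xi$ is supported in a small ball about the origin.

Let $G^c$ be the connected subgroup generated by $S$, $X$ and $O$. Near the identity, $(y,\mathsf p)\mapsto g\mathsf h_y\mathsf p$ is a chart of $\mathcal F$, uniformly in $g$. In this chart the Haar measure is $dy\,d\mathsf p$, where $d\mathsf p$ is a right Haar measure of $G^c$. Conjugation by $\mathsf a_r$ does not expand $G^c$. So for $\mathsf p$ within distance $\epsilon$ of the identity,
\[
|A(g\mathsf h_y\mathsf p\,\mathsf a_r,E)-A(g\mathsf h_y\mathsf a_r,E)|\leq C\epsilon\|A\|_{C^1}.
\]
Average over $\mathsf p$ against a bump function of width $\epsilon$ and apply \eqref{mixing}. This bounds the left side of \eqref{equi} by $C_\xi(\epsilon+\epsilon^{-C}e^{-\gamma_0r})\|A\|_{C^{k_0}}$. Optimizing in $\epsilon$ settles the case $\eta=1$.

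Now let $\eta=e^{-r'}$. If $r'\leq r$, the identity $\mathsf h_{\eta y}\mathsf a_r=\mathsf a_{r'}\mathsf h_y\mathsf a_{r-r'}$ reduces \eqref{equi} to the previous case. If $r'>r$, the bound is trivial.

We turn to derivatives. The fields $X$ and $O$ commute with $e^{uL}$, while
\[
Se^{uL}A=e^{uL}(e^{-su}SA),\qquad Ue^{uL}A=e^{uL}(e^{su}UA),\qquad\partial_Ee^{uL}A=e^{uL}\big(\partial_EA+us^{-1}XA\big).
\]
Since $\Bv$ is bounded on each $C^r$, these identities give \eqref{horo3}. They also show that each component of $\nabla^ce^{uL}A$ has the form $e^{uL}A'$, where
\begin{equation}\label{Aprime}
\overline{A'}=0,\qquad\|A'\|_{C^r}\leq C_r(1+u)\|A\|_{C^{r+1}}.
\end{equation}

The derivative $\partial_E$ commutes with $\Av^\eta_\xi$. For an element $Z$ of the Lie algebra,
\[
Z\Av^\eta_\xi F(g,E)=\int\xi(y)\,\big[(\mathrm{Ad}(\mathsf h_{-\eta y})Z)F\big](g\mathsf h_{\eta y},E)\,dy .
\]
The components of $\mathrm{Ad}(\mathsf h_{-\eta y})Z$ are polynomials in $\eta y$. If $Z$ is one of $S,X,O$, the $U$-components vanish at $\eta y=0$, so they are divisible by $\eta$. Moreover $\eta\Av^\eta_\xi U^\alpha F=-\Av^\eta_{\partial_\alpha\xi}F$.

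Suppose therefore that either $\eta=1$ or $Z$ belongs to $\nabla^c$. Then $Z\Av^\eta_\xi F$ is a finite sum of terms $\eta^i\Av^\eta_{\xi'}F'$. Here $i\geq0$, the weight $\xi'\in C_c^\infty$ does not depend on $\eta$, and $F'$ is either $F$ or a component of $\nabla^cF$.

Take $\gamma=\gamma_1s_-/2$. Iterating this description with $\eta=1$, and using \eqref{equi} and \eqref{Aprime}, gives \eqref{horo1}. Applying it once for each $\eta$, and using $\int_0^1\eta^{-\gamma_1}d\eta<\infty$, gives \eqref{horo2}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} R. Arbon and J. Bedrossian, \emph{Stability of stochastically driven Couette flow in 2D with Navier boundary conditions at high Reynolds number via averaging principle}, arXiv preprint, June 2025.

\bibitem{BLS} W. Bahsoun, C. Liverani and F. M. S\'elley, \emph{Globally coupled Anosov diffeomorphisms: statistical properties}, Comm. Math. Phys. 400 (2023).

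\bibitem{Bal} R. Balescu, \emph{Irreversible processes in ionized gases}, Phys. Fluids 3 (1960).

\bibitem{BLB} T. Bodineau and P. Le Bris, \emph{Linear Landau equation as a limit of a tagged particle in mean field interaction with a free gas}, arXiv:2602.16440.

\bibitem{BH} W. Braun and K. Hepp, \emph{The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles}, Comm. Math. Phys. 56 (1977).

\bibitem{CLO} G. Canestrari, C. Liverani and S. Olla, \emph{Heat equation from a deterministic dynamics}, arXiv preprint, 2023.

\bibitem{CHR} Y. Chaubet, D. Han-Kwan and G. Rivi\`ere, \emph{Nonlinear chaotic Vlasov equations}, arXiv preprint, 2024.

\bibitem{DP} A. Debussche and U. Pappalettera, \emph{Second order perturbation theory of two-scale systems in fluid dynamics}, J. Eur. Math. Soc. (2024).

\bibitem{DZ} A. Dembo and O. Zeitouni, \emph{Large Deviations Techniques and Applications}, 2nd ed., Springer, 1998.

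\bibitem{DHM} Y. Deng, Z. Hani and X. Ma, \emph{Long time derivation of the Boltzmann equation from hard sphere dynamics}, arXiv:2408.07818.

\bibitem{Dol} D. Dolgopyat, \emph{Averaging and invariant measures}, Mosc. Math. J. 5 (2005).

\bibitem{DL} D. Dolgopyat and C. Liverani, \emph{Energy transfer in a fast-slow Hamiltonian system}, Comm. Math. Phys. 308 (2011).

\bibitem{Due} M. Duerinckx, \emph{On the size of chaos via Glauber calculus in the classical mean-field dynamics}, Comm. Math. Phys. 382 (2021).

\bibitem{DLB} M. Duerinckx and C. Le Bihan, \emph{Lenard--Balescu thermalization: rigorous derivation from a toy model}, arXiv:2511.10778.

\bibitem{DSR} M. Duerinckx and L. Saint-Raymond, \emph{Lenard--Balescu correction to mean-field theory}, Probab. Math. Phys. 2 (2021), 27--69.

\bibitem{DW} M. Duerinckx and R. Winter, \emph{Well-posedness of the Lenard--Balescu equation with smooth interactions}, arXiv:2111.13320.

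\bibitem{JN} J. Jung and T. T. Nguyen, \emph{Regular Lenard--Balescu equations in a periodic box}, arXiv:2605.27802.

\bibitem{Kha} R. Z. Khasminskii, \emph{On the principle of averaging the It\^o stochastic differential equations}, Kybernetika 4 (1968).

\bibitem{KM} D. Y. Kleinbock and G. A. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2, 171 (1996).

\bibitem{Lan} O. E. Lanford III, \emph{Time evolution of large classical systems}, Lecture Notes in Physics 38, Springer, 1975.

\bibitem{Len} A. Lenard, \emph{On Bogoliubov's kinetic equation for a spatially homogeneous plasma}, Ann. Physics 10 (1960).

\bibitem{Moo} C. C. Moore, \emph{Exponential decay of correlation coefficients for geodesic flows}, in Group Representations, Ergodic Theory, Operator Algebras, and Mathematical Physics, Springer, 1987.

\bibitem{Ros} N. Rostoker, \emph{Superposition of dressed test particles}, Phys. Fluids 7 (1964).

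\bibitem{Rue} D. Ruelle, \emph{Differentiation of SRB states}, Comm. Math. Phys. 187 (1997).

\bibitem{Tan} M. Tanzi, \emph{Uniformly expanding coupled maps: self-consistent transfer operators and propagation of chaos}, Comm. Math. Phys. 403 (2023).

\end{thebibliography}

\end{document}
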